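\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Gibbs states of the planar Coulomb gas]{A Gibbs state of the planar Coulomb gas at $\beta=2$ is a mixture of determinantal processes attached to conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

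\begin{document}

\begin{abstract}
Theorem \ref{thm:gibbs} describes the Gibbs states of the two-dimensional Coulomb gas at inverse temperature $\beta=2$, with no assumption of stationarity or growth. The pure states are determinantal. Apart from the empty one, they are attached to the plane, to half-planes, to strips, to parabolas and to ellipses. Theorem \ref{thm:limits} lists all microscopic limits of random normal matrices near a point where the Laplacian of the potential is continuous and positive, and Theorem \ref{thm:univ} reads the limit off the blow-up of the droplet. We obtain edge universality for $C^2$ potentials, and universality near cusps, near double points and in thin droplets. The proofs carry the division property of polynomials from orthogonal polynomial ensembles to infinite volume, and then use the classification, given in Theorem \ref{thm:div}, of the subspaces of the Fock space with this property.
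\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the main results}
We determine the infinite-volume states of the planar Coulomb gas at $\beta=2$. They are introduced in Section \ref{sec:conic}. They appear as Gibbs states in Section \ref{sec:introgibbs} and as scaling limits of random normal matrices in Section \ref{sec:introlimits}.

\subsubsection{Conic processes}\label{sec:conic}
Write $z=x+iy$, $dA=\pi^{-1}dx\,dy$, $\Delta=\partial\bar\partial$ and $D_r=\{|z|<r\}$. The Fock space $\F$ consists of the entire functions in $L^2(\C,\mu)$, where $d\mu=e^{-|z|^2}dA$. Its reproducing kernel is $e^{z\bar w}$. A closed subspace $H\subset\F$ has a reproducing kernel $K_H$, which defines a determinantal point process $\P_H$ on $(\C,\mu)$. The intensity of $\P_H$ with respect to $dA$ is
\[R_H(z)=K_H(z,z)e^{-|z|^2}\le1 .\]

An \emph{unbounded conic region} is the plane, a closed half-plane, a closed strip of positive width, or the closed convex set bounded by a parabola. We attach to such a region $S$ a subspace $H_S\subset\F$ with kernel
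\begin{equation}\label{eq:kernel}
K_S(z,w)=\int_I e_s(z)\overline{e_s(w)}\,ds .
\end{equation}
If $S=\{x\in I\}$, where $I\subset\R$ is a closed interval, bounded or not, we take
\begin{equation}\label{eq:strip}
e_s(z)=(2/\pi)^{1/4}\exp\left(2sz-s^2-z^2/2\right).
\end{equation}
If $S=\{x\le-4y^2/\kappa^3\}$ with $\kappa>0$, we take $I=[0,\infty)$, $\tau=\kappa^2/4$ and
\begin{equation}\label{eq:parabola}
e_s(z)=(2\pi)^{1/4}\kappa\exp\left(z^2/2+\tau\kappa(z+s)+2\tau^3/3\right)\Ai\left(\kappa(z+s)+\tau^2\right).
\end{equation}
The other regions are images of these under Euclidean motions. Their spaces are obtained by applying the unitary operators $f\mapsto f(e^{-i\vartheta}z)$ and $f\mapsto e^{\bar az-|a|^2/2}f(z-a)$; by Lemma \ref{lem:compare}, the choice of the motion is immaterial. We write $\P_S$ and $R_S$ for the process and its intensity. The plane gives the Ginibre process and a half-plane gives the edge process of Forrester and Honner \cite{FH}. Strips and parabolas give the weakly non-Hermitian processes of Fyodorov, Khoruzhenko and Sommers \cite{FKS} and of Bender \cite{Be}.

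For $G(z)=\exp(\alpha z^2/2+bz)$ with $|\alpha|<1$, $b\in\C$, and for an integer $m\ge0$, set
\[H_{m,G}=\{pG:\ p\text{ is a polynomial of degree less than }m\}.\]
The corresponding process $\P_{m,G}$ is an elliptic Ginibre ensemble of $m$ particles, and is empty if $m=0$. We call the processes $\P_S$ and $\P_{m,G}$ \emph{conic}.

\subsubsection{Gibbs states}\label{sec:introgibbs}
Let $\omega$ be a measure on $\C$ with infinite support, for which the polynomials of degree less than $N$ are square integrable. The $N$-point \emph{orthogonal polynomial ensemble} with weight $\omega$ is the probability measure proportional to
\[\prod_{1\le i<j\le N}|z_i-z_j|^2\prod_{i=1}^Nd\omega(z_i).\]
For a locally finite random set $X\subset\C$, let $\G_r$ be the sigma-algebra generated by $X\setminus D_r$ and $\#(X\cap D_r)$. It decreases with $r$, and we put $\G_\infty=\bigcap_r\G_r$.

\begin{defi}\label{def:gibbs}
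A point process $\P$ on $\C$ is a \emph{Gibbs state} if, for every $r\in\N$, the conditional law of $X\cap D_r$ given $\G_r$ is almost surely an orthogonal polynomial ensemble on $D_r$ with weight $e^hd\mu$, for some function $h$ harmonic in $D_r$. A Gibbs state is \emph{pure} if $\G_\infty$ is trivial under it.
\end{defi}

These are the canonical Dobrushin--Lanford--Ruelle equations of the one-component plasma at $\beta=2$, and $h$ is the potential of the exterior charges. We let $h$ depend on the condition in an arbitrary way, so every locally uniformly convergent method of summing the exterior field is covered.

\begin{thm}\label{thm:gibbs}
If $\P$ is a Gibbs state, then $\P(\,\cdot\,|\G_\infty)$ is almost surely a conic process. Conversely, every conic process is a pure Gibbs state.
\end{thm}

\begin{cor}\label{cor:stat}
A translation invariant Gibbs state is a mixture of the Ginibre process and the empty process.
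\end{cor}

The Gibbs property of the Ginibre process is due to Bufetov and Qiu \cite{BQ}. Lebl\'e \cite{Le} established the equations for bulk limit points at every $\beta$, and asked about uniqueness and about the edge. Boursier and Lebl\'e \cite{BoL} have since proved uniqueness within a class of good states, for a range of temperatures that includes $\beta=2$. Theorem \ref{thm:gibbs} concerns $\beta=2$ only, but it needs no a priori estimate and includes the states that have a boundary.

\subsubsection{Microscopic limits of random normal matrices}\label{sec:introlimits}
We call a sequence of weights $\omega_n$ \emph{asymptotically flat} if, for every $r$ and all large $n$, we have $d\omega_n=e^{-Q_n}dA$ on $D_r$ with $Q_n\in C^2(D_r)$, and $\sup_{D_r}|\Delta Q_n-1|\to0$. Convergence of processes in this section means locally uniform convergence of all correlation functions.

\begin{thm}\label{thm:limits}
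Let $\P_n$ be orthogonal polynomial ensembles with asymptotically flat weights and arbitrary numbers of particles. Then a subsequence of $\P_n$ converges, either to a conic process, or to a mixture $(1-\theta)\P_{m-1,G}+\theta\P_{m,G}$ with $m\ge1$ and $0<\theta<1$.
\end{thm}

\begin{rem}
Every process of this list occurs. A conic process is the limit of its own conditional measures, by Theorem \ref{thm:gibbs}. The mixtures arise from $m$ particles with the weights $|G|^2\mu+cn^{2-2m}\delta_n$.
\end{rem}

The limit is selected by the droplet. Let $Q:\C\to\R\cup\{+\infty\}$. We call a compact set $\Sigma$ the \emph{droplet} of $Q$ of mass $N$ if $Q$ is $C^2$ near $\Sigma$, the measure $d\sigma=\chi_\Sigma\Delta Q\,dA$ is positive of mass $N$, and, for some constant $c$, the function
\begin{equation}\label{eq:droplet}
V(z)=c+\int\log|z-w|^2\,d\sigma(w)
\end{equation}
satisfies $V=Q$ on $\Sigma$ and $V\le Q$ almost everywhere. Thus $\sigma$ is the equilibrium measure. The droplet exists, for instance, if $Q\in C^2(\C)$ and $\liminf_{z\to\infty}Q(z)/\log|z|^2>N$, see \cite{HM}.

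\begin{thm}\label{thm:univ}
Let $\P_n$ be $N_n$-point orthogonal polynomial ensembles with asymptotically flat weights $e^{-Q_n}dA$, and let $\Sigma_n$ be the droplet of $Q_n$ of mass $N_n$. Assume that, within distance $1$ of $\Sigma_n$, the function $Q_n$ is $C^2$ and $\Delta Q_n\le M$, with $M$ independent of $n$. If $\chi_{\Sigma_n}\to\chi_S$ in $L^1_{\mathrm{loc}}$ for a set $S$ of infinite area, then $S$ is an unbounded conic region up to a null set, and $\P_n$ converges to $\P_S$.
\end{thm}

Nothing is assumed on the topology of the droplet or on the smoothness of its boundary. For droplets of microscopic thickness, the theorem gives the universality of the processes of \cite{FKS} and \cite{Be}. For a fixed potential it yields the following.

\begin{cor}\label{cor:fixed}
Let $Q\in C^2(\C)$ satisfy $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$, and let $\Sigma$ be its droplet of mass $1$. Assume that $0\in\partial\Sigma$ and $\Delta Q(0)>0$, and put $\ell_N=\sqrt{N\Delta Q(0)}$. Let $X_N$ be the $N$-point ensemble with weight $e^{-NQ}dA$.
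\begin{enumerate}
\item[$(i)$] If, near $0$, we have $\Sigma=\{x\le f(y)\}$ with $f\in C^1$ and $f(0)=f'(0)=0$, then $\ell_NX_N$ converges to $\P_{\{x\le0\}}$.
\item[$(ii)$] Suppose that, near $0$, the part of $\Sigma$ in the upper half-plane is $\{f_1(y)\le x\le f_2(y)\}$ with $f_j\in C^1$ and $f_j(0)=f_j'(0)=0$, as at a cusp or a double point. Let $y_N\downarrow0$ satisfy $\ell_N(f_2-f_1)(y_N)\to2T\in(0,\infty)$, and put $p_N=\frac12(f_1+f_2)(y_N)+iy_N$. Then $\ell_N(X_N-p_N)$ converges to $\P_{\{|x|\le T\}}$.
\end{enumerate}
\end{cor}

For universality in the bulk, see \cite{AHM}. Ameur, Kang and Makarov \cite{AKM} obtained subsequential limits at the boundary by a normal families argument, and identified them under a hypothesis of translation invariance. Hedenmalm and Wennman \cite{HW} proved $(i)$ for real-analytic potentials, under regularity and connectivity assumptions on the droplet. Cronvall and Wennman \cite{CW} treat regular edges of droplets with several components, as well as hard edges. They embed the limit space in a space of Paley--Wiener type and construct peaking polynomials, and the two bounds in our proof of Theorem \ref{thm:univ} play similar roles.

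The scaling in $(ii)$ was introduced by Ameur, Kang, Makarov and Wennman \cite{AKMW}. They showed that it produces non-trivial subsequential limits and found the translation invariant candidates, leaving the identification open. As far as we know, convergence to the strip and parabola processes was previously available only for special ensembles, or conditionally on translation invariance; see \cite{ACV}, \cite{AB}.

\subsubsection{Subspaces with the division property}
\begin{defi}
A \emph{division space} is a non-zero closed subspace $H\subset\F$ such that $f/(z-a)\in H$ whenever $f\in H$, $a\in\C$ and $f(a)=0$.
\end{defi}

\begin{thm}\label{thm:div}
The division spaces are exactly the spaces $H_{m,G}$ with $m\ge1$ and the spaces $H_S$, where $S$ is an unbounded conic region.
\end{thm}

On the line, the division property leads to integrable kernels and to de Branges spaces \cite{BR}, \cite{Ro}. In Fock-type spaces it was studied, under the name of near invariance, by Aleman, Baranov, Belov and Hedenmalm \cite{ABBH}. They proved an ordering theorem for spaces of slow growth and showed that it fails for larger ones. Theorem \ref{thm:div} gives the complete list for the classical Fock space.

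\subsection{The scheme of the proof}
Our starting point is the method of Bufetov and Lazag \cite{BL}. They verify a nonlinear property for the conditional measures of a process, which are orthogonal polynomial ensembles, and transfer it to the process by a reverse martingale and tail triviality. There, the process is known to be determinantal and the property is the Giambelli identity. Here we transfer the determinantal form itself, together with the fact that a polynomial can be divided by its linear factors.

A limit of projection kernels need not be a projection, because part of the norm of a polynomial may escape to infinity. Division by $z-a$ destroys that part. So, up to one dimension, every limit is governed by a division space.

Liouville's theorem shows that membership in a division space $H$ is essentially a growth condition. Combined with the Ohsawa--Takegoshi theorem, this places $-\log R_H$ within $O(\log|z|)$ of a global solution of the obstacle problem. Such solutions were classified by Sakai: they vanish on conics. Finally, an error $O(\log|z|)$ does not affect the growth condition in infinite dimension. This is also why bounds on the intensity that lose polynomial factors suffice to identify the exact limit in Theorem \ref{thm:univ}.

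\subsection{Organization of the paper}
Section \ref{sec:background} collects the results that we quote. In Section \ref{sec:div} we attach a conic to every infinite-dimensional division space. Section \ref{sec:models} studies the spaces $H_S$ and completes the proof of Theorem \ref{thm:div}. Limits of orthogonal polynomial ensembles are treated in Section \ref{sec:limits}, and Gibbs states in Section \ref{sec:gibbs}.

\section{Determinantal processes and the obstacle problem}\label{sec:background}
We use the following standard facts, see \cite{So}. An $N$-point orthogonal polynomial ensemble is determinantal, and its kernel is the reproducing kernel of the polynomials of degree less than $N$ in $L^2(\omega)$. Locally uniform convergence of kernels implies weak convergence of the processes. If the restriction $K_W$ of a Hermitian correlation kernel to a bounded set $W$ has norm less than $1$, then the Janossy densities in $W$ are a constant multiple of the determinants of the kernel $K_W(1-K_W)^{-1}$.

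In our normalization, the Riesz measure $\Delta V\,dA$ of $V=\log|z|^2$ is the unit mass at $0$. A \emph{solution of the obstacle problem} in a domain is a continuous function $u\ge0$ with $\Delta u=\chi_{\{u>0\}}$ in the sense of distributions. In a disc, a solution exists for any smooth non-negative boundary values \cite{PSU}. We also need the following consequence of Harnack's inequality and interior $W^{2,p}$ estimates.

\begin{prop}\label{prop:compact}
Let $u_n\ge0$ be continuous functions on discs exhausting $\C$, with $\Delta u_n$ locally uniformly bounded. Assume that $u_n(z_n)$ is bounded for some bounded sequence $z_n$. Then a subsequence converges locally uniformly to a function $u\in W^{2,2}_{\mathrm{loc}}$, and $\Delta u=0$ almost everywhere on $\{u=0\}$.
\end{prop}

\begin{prop}[Sakai \cite{Sa}; see also {\cite[Theorem 1.1]{EFW}} and {\cite[Chapter 5]{PSU}}]\label{prop:sakai}
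Let $u$ solve the obstacle problem in $\C$. The set $\{u=0\}$ is convex. If it has non-empty interior, it is a filled ellipse or an unbounded conic region.
\end{prop}

Two solutions in $\C$ with the same unbounded conic region $S$ as zero set differ by a harmonic function vanishing on $S$, so they coincide. We denote this solution by $u_S$. It is computed in Section \ref{sec:models}.

\begin{prop}[Ohsawa--Takegoshi \cite{OT}]\label{prop:OT}
There is an absolute constant $C$ such that, for every continuous subharmonic function $V$ on $\C$ and every $w\in\C$, some entire function $f$ satisfies $f(w)=1$ and
\[\int|f(z)|^2e^{-V(z)}(1+|z-w|^2)^{-2}\,dA(z)\le Ce^{-V(w)}.\]
\end{prop}

\section{Division spaces}\label{sec:div}
\subsection{A growth condition for membership}
Repeated division shows that the elements of a division space have no common zero. Hence $K_H(z,z)>0$ everywhere. The quotient of Cauchy transforms in the next proof is a device from de Branges' ordering theorem \cite{dB}, also used in \cite{ABBH}.

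\begin{lem}\label{lem:growth}
Let $H$ be a division space. An entire function $f$ belongs to $H$ as soon as
\[\int(1+|z|^2)\frac{|f(z)|^2}{K_H(z,z)}\,dA(z)<\infty .\]
\end{lem}

\begin{proof}
Since $K_H(z,z)\le e^{|z|^2}$, both $f$ and $zf$ lie in $\F$. Fix $g\in\F\ominus H$ of norm $1$. For $h\in\F$ put
\[C_h(z)=\int\frac{h(\zeta)\overline{g(\zeta)}}{z-\zeta}\,d\mu(\zeta).\]
The function $h\bar ge^{-|\zeta|^2}$ has norm at most $\|h\|$ in both $L^1(dA)$ and $L^\infty$. Therefore $C_h$ is continuous, tends to $0$ at infinity, and satisfies $|C_h|\le3\|h\|$ and $\bar\partial C_h=h\bar ge^{-|z|^2}$.

If $h_1,h_2\in H$, the function
\[\zeta\mapsto\frac{h_1(z)h_2(\zeta)-h_2(z)h_1(\zeta)}{z-\zeta}\]
belongs to $H$ and is thus orthogonal to $g$. This means that $h_1C_{h_2}=h_2C_{h_1}$. As $H$ has no common zero, there is a continuous function $\varphi$ on $\C$ with $C_h=h\varphi$ for all $h\in H$, and $\bar\partial\varphi=\bar ge^{-|z|^2}$. The choice $h=K_H(\cdot,z)$ gives
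\[|\varphi(z)|\le3K_H(z,z)^{-1/2}.\]
Hence $f\varphi$ and $zf\varphi$ belong to $L^2(dA)$.

The function $f\varphi-C_f$ is entire by Weyl's lemma. It tends to $0$ at infinity by the mean value property, so it vanishes. Consequently
\[zf\varphi=zC_f=\langle f,g\rangle+C_{zf}.\]
The left side is square integrable and $C_{zf}$ tends to $0$, so $\langle f,g\rangle=0$.
\end{proof}

\subsection{Peaking functions}
\begin{lem}\label{lem:peak}
Let $V$ be continuous and subharmonic on $\C$. Assume that $\Delta V\ge b$, where $0\le b\le2$, $b$ vanishes outside $D_r$, and $\int b\,dA=3$. Then for every $w\in\C$ there is an entire function $f$ with $f(w)=1$ and
\[\int(1+|z|^2)|f|^2e^{-V}dA\le C(1+|w|^2)^5e^{-V(w)},\]
where $C$ depends only on $r$.
\end{lem}

\begin{proof}
The continuous function $P(z)=\int\log|z-\zeta|^2\,b(\zeta)\,dA(\zeta)$ differs from $3\log(1+|z|^2)$ by at most a constant depending on $r$. Apply Proposition \ref{prop:OT} to the subharmonic function $V-P$, and use $1+|z-w|^2\le2(1+|z|^2)(1+|w|^2)$.
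\end{proof}

\subsection{The conic of a division space}
For positive functions on $\C$, we write $F_1\approx F_2$ if $|\log(F_1/F_2)|\le C\log(2+|z|)$ for some constant $C$.

\begin{prop}\label{prop:envelope}
If $H$ is an infinite-dimensional division space, then $R_H\approx e^{-u_S}$ for some unbounded conic region $S$.
\end{prop}

\begin{proof}
The function $U(z)=\log K_H(z,z)$ is smooth and subharmonic, and $U\le|z|^2$. We first show that, for every $m\in\N$, there is a radius $r_m$ such that
\begin{equation}\label{eq:mass}
\int_{D_{r_m}}\Delta V\,dA\ge m\quad\text{for every subharmonic }V\text{ with }U\le V\le|z|^2 .
\end{equation}
Choose $h\in H$ of norm $1$ vanishing at $0$ to order at least $m+1$. Since $V\ge\log|h|^2$, the mean of $V$ over $\partial D_r$ is at least $2(m+1)\log r-C_h$ for $r>1$. Its mean over $\partial D_1$ is at most $1$. By Jensen's formula, the difference of these means is at most $2\log r$ times the Riesz mass of $D_r$. This gives \eqref{eq:mass}.

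Put $u^0=|z|^2-U=-\log R_H$, so that $u^0\ge0$ and $\Delta u^0\le1$. For $r>r_3$, let $u_r$ solve the obstacle problem in $D_r$ with boundary values $u^0$. On the open set $\{u_r>u^0\}$ we have $\Delta(u_r-u^0)\ge0$, so this set is empty by the maximum principle. Define
\[V_r=|z|^2-u_r\ \text{ in }D_r,\qquad V_r=U\ \text{ outside }D_r .\]
This function is continuous, is subharmonic in $D_r$, and satisfies $U\le V_r\le|z|^2$. It is therefore subharmonic on $\C$. In $D_r$ we have $\Delta V_r\le1$. By \eqref{eq:mass}, Lemma \ref{lem:peak} applies to $V_r$ with a constant independent of $r$.

Let $f$ be the function that it provides at a point $w$. Since $V_r=U$ outside a bounded set, Lemma \ref{lem:growth} gives $f\in H$. Since $V_r\le|z|^2$, we obtain
\[K_H(w,w)^{-1}\le\|f\|^2\le C(1+|w|^2)^5e^{-V_r(w)}.\]
Thus, with $C'$ independent of $r$,
\[u_r\le u^0\le u_r+5\log(1+|z|^2)+C'\quad\text{in }D_r .\]

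By Proposition \ref{prop:compact}, the functions $u_r$ converge along a sequence $r\to\infty$ to a solution $u$ of the obstacle problem in $\C$, and $R_H\approx e^{-u}$. The Riesz measure of $|z|^2-u$ is $\chi_{\{u=0\}}dA$, so $\{u=0\}$ has infinite area by \eqref{eq:mass}. Proposition \ref{prop:sakai} completes the proof.
\end{proof}

\section{The spaces attached to conics}\label{sec:models}
\subsection{Multiplication, division and intensity}
\begin{prop}\label{prop:models}
Let $S$ be an unbounded conic region.
\begin{enumerate}
\item[$(i)$] The space $H_S$ has a dense subspace $\cD$ with $z\cD\subset\cD$.
\item[$(ii)$] If $f\in H_S$ and $zf\in\F$, then $zf\in H_S$.
\item[$(iii)$] The space $H_S$ is a division space.
\item[$(iv)$] We have $R_S\approx e^{-u_S}$.
\end{enumerate}
\end{prop}

\begin{proof}
These statements are invariant under Euclidean motions, so we only consider \eqref{eq:strip} and \eqref{eq:parabola}. In both cases
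\[\cB\psi(z)=\int_\R\psi(s)e_s(z)\,ds\]
is a unitary operator from $L^2(\R)$ onto $\F$. For \eqref{eq:strip} it is the Bargmann transform. For \eqref{eq:parabola} it is the Bargmann transform composed with the unitary operator with kernel $\kappa\Ai(\kappa(t+s))$; this follows from the classical identity
\[e^{\tau\partial^2}\Ai(\xi)=e^{\tau\xi+2\tau^3/3}\Ai(\xi+\tau^2).\]
Hence \eqref{eq:kernel} is the reproducing kernel of $H_S=\cB L^2(I)$.

Define
\[\cA\psi=s\psi-\tfrac12\psi'\ \text{ in case \eqref{eq:strip}},\qquad
\cA\psi=\kappa^{-3}\psi''+\tfrac12\psi'-s\psi\ \text{ in case \eqref{eq:parabola}},\]
and let $\cA^*$ be the formal adjoint. Differentiating $e_s(z)$ and integrating by parts, we find for $\phi\in C_c^\infty(\R)$ that
\begin{equation}\label{eq:intertwine}
z\cB\phi=\cB\cA\phi,\qquad(\cB\phi)'=\cB\cA^*\phi .
\end{equation}
So $(i)$ holds with $\cD=\cB C_c^\infty(\operatorname{int}I)$.

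Expansion in monomials gives $\langle zf,g\rangle=\langle f,g'\rangle$ whenever $f,zf,g,g'\in\F$. Take $g=\cB\phi$ with $\phi\in C_c^\infty(\R\setminus I)$. These functions are dense in $\F\ominus H_S$, and $g'\perp H_S$ by \eqref{eq:intertwine}. This proves $(ii)$.

For $(iii)$, let $f\in H_S$ vanish at $a$, and write $f/(z-a)=\cB\psi$ with $\psi\in L^2(\R)$. Testing $f$ against the same functions $g$ shows that $(\cA-a)\psi=0$ on $\R\setminus I$. In case \eqref{eq:strip}, the solutions are multiples of $e^{(s-a)^2}$. The components of $\R\setminus I$ are unbounded, so $\psi$ vanishes on them. In case \eqref{eq:parabola}, we have for $s<0$
\[\psi(s)=e^{-\tau\kappa s}\,Y\left(\kappa(s+a)+\tau^2\right),\qquad Y''(\xi)=\xi Y(\xi).\]
As $\psi\in L^2$, the functions $Y$ and $Y''$, and hence $Y'$, decay exponentially along this half-line. Every solution of the Airy equation is $O(e^{C\sqrt{|s|}})$ there, together with its derivative. So the Wronskian of $Y$ with every solution is zero, and $Y=0$. In both cases $\psi\in L^2(I)$, as required.

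We turn to $(iv)$. In case \eqref{eq:strip} it follows from
\[R_S(z)=\sqrt{2/\pi}\int_Ie^{-2(x-s)^2}ds,\qquad u_S(z)=2\operatorname{dist}(x,I)^2 .\]
In case \eqref{eq:parabola}, write $(\kappa z+\tau^2)^{1/2}=p+iq$ with $p\ge0$, so that $S=\{p\le\tau\}$. Put
\[W(z)=2y^2-2\tau\kappa x-\frac{4\tau^3}3+\frac43\Re(\kappa z+\tau^2)^{3/2}
=(p-\tau)^2\left(\frac{2q^2}\tau+\frac{4p+2\tau}3\right).\]
The first expression gives $\Delta W=1$ outside $S$ and $\partial_xW=2\kappa(p-\tau)$. The second shows that $W\ge0$ and that $W$ vanishes to second order on $\partial S$. As $p$ is non-decreasing in $x$, we obtain
\[u_S(z)=\chi_{\C\setminus S}(z)W(z)=\min_{s\ge0}W(z+s).\]
The minimum is attained at the first $s_0\ge0$ with $p(z+s_0)\ge\tau$, and $s_0\le|z|$.

By the classical asymptotics of the Airy function, $|\Ai(\xi)|^2\exp(\frac43\Re\xi^{3/2})$ is bounded on $\C$, and is at least $c(1+|\xi|)^{-1/2}$ on $\{\Re\xi^{1/2}\ge\tau\}$. (This set contains no zero of $\Ai$. In its part where $|\arg\xi|\ge2\pi/3$ we have $\Re\xi^{3/2}\le-2\tau|\xi|$, so one exponential dominates.) Therefore
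\[c(1+|z+s|)^{-1/2}e^{-W(z+s)}\chi_{\{s\ge s_0\}}\le|e_s(z)|^2e^{-|z|^2}\le Ce^{-W(z+s)} .\]
Since $\partial_xW(z+s)\ge2\kappa\tau$ for $s\ge C(1+|z|)$, the upper bound gives $R_S\le C(1+|z|)e^{-u_S}$. On the interval $s_0\le s\le s_0+(1+|z|)^{-1}$ we have $W(z+s)\le u_S(z)+C$, so the lower bound gives $R_S\ge c(1+|z|)^{-3/2}e^{-u_S}$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:div}}
\begin{lem}\label{lem:compare}
Let $S$ be an unbounded conic region.
\begin{enumerate}
\item[$(i)$] If $f\in\F$ and $\int(1+|z|^2)^{-k}|f|^2K_S(z,z)^{-1}dA<\infty$ for some $k\in\N$, then $f\in H_S$.
\item[$(ii)$] If $H$ is a division space and $R_H\approx e^{-u_S}$, then $H=H_S$.
\end{enumerate}
\end{lem}

\begin{proof}
In $(i)$ we may assume $k\ge2$, so that the elements of $H_S$ satisfy the hypothesis too. Choose $h\in\cD$ with $h(0)\ne0$, and a polynomial $p$ such that $f-ph$ vanishes at $0$ to order at least $k+1$. By Lemma \ref{lem:growth}, the function $(f-ph)/z^{k+1}$ belongs to $H_S$. Applying Proposition \ref{prop:models}$(ii)$ $k+1$ times, we get $f-ph\in H_S$, and so $f\in H_S$.

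In $(ii)$ we have $K_H(z,z)\approx K_S(z,z)$ by Proposition \ref{prop:models}$(iv)$. Every $f\in H$ satisfies $|f(z)|^2\le\|f\|^2K_H(z,z)$, so $H\subset H_S$ by $(i)$. If $f\in\cD$, then $|z^kf(z)|^2\le C_kK_S(z,z)$ for every $k$, so $f\in H$ by Lemma \ref{lem:growth}. Since $\cD$ is dense in $H_S$, the two spaces coincide.
\end{proof}

We can now prove Theorem \ref{thm:div}. The spaces $H_{m,G}$ clearly have the division property, and the spaces $H_S$ have it by Proposition \ref{prop:models}. An infinite-dimensional division space is some $H_S$, by Proposition \ref{prop:envelope} and Lemma \ref{lem:compare}.

If $H$ has finite dimension $m$, it contains a non-zero function of the form $z^{m-1}G$ with $G$ entire. Then $G,zG,\dots,z^{m-1}G$ is a basis of $H$. If $G$ vanished at a point $a$, the function $G/(z-a)$ would be a further independent element. So $G$ is a zero-free element of $\F$. By Hadamard's theorem it is a multiple of $\exp(\alpha z^2/2+bz)$, and integrability forces $|\alpha|<1$. \qed

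\section{Limits of orthogonal polynomial ensembles}\label{sec:limits}
\subsection{The proof of Theorem \ref{thm:limits}}
Let $\rho_n\to\infty$, and let $\varepsilon_n$ be the convolution of $\log|z|^2$ with $\chi_{D_{\rho_n}}(\Delta Q_n-1)\,dA$. If $\rho_n$ grows slowly enough, then $\sup_{D_{\rho_n}}|\varepsilon_n|\to0$. On $D_{\rho_n}$ we have
\[d\omega_n=|G_n|^2e^{-\varepsilon_n}d\mu\]
for a zero-free holomorphic function $G_n$. Let $\mathcal P_n\subset L^2(\omega_n)$ be the space of polynomials that defines $\P_n$, with norm $\|\cdot\|_n$ and reproducing kernel $k_n$. On $D_{\rho_n}$, the process $\P_n$ has the correlation kernel
\[K_n(z,w)=G_n(z)k_n(z,w)\overline{G_n(w)}\]
with respect to $e^{-\varepsilon_n}\mu$. By the mean value inequality for the functions $G_np$, these kernels are locally uniformly bounded. Passing to a subsequence, we may assume that $K_n\to K$ locally uniformly. Then $\P_n$ converges to the determinantal process with kernel $K$ on $(\C,\mu)$.

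Let $\cH$ be the Hilbert space of entire functions with reproducing kernel $K$, and let $\|\cdot\|_K$ be its norm. It has two properties.
\begin{enumerate}
\item[(a)] If $p_n\in\mathcal P_n$, $G_np_n\to f$ locally uniformly and $\limsup\|p_n\|_n\le B$, then $f\in\cH\cap\F$, $\|f\|_K\le B$ and $\|f\|\le B$.
\item[(b)] Every $f\in\cH$ is a locally uniform limit of functions $G_np_n$ with $p_n\in\mathcal P_n$ and $\|p_n\|_n\to\|f\|_K$.
\end{enumerate}
In (a), the first bound holds because the kernel $B^2K(z,w)-f(z)\overline{f(w)}$ is a limit of positive semidefinite kernels, and the second is Fatou's lemma. Property (b) is clear for finite combinations of the functions $K(\cdot,w)$, and follows in general by a diagonal argument.

In particular $\cH\subset\F$ and $\|f\|\le\|f\|_K$. The set
\[H=\{f\in\cH:\ \|f\|_K=\|f\|\}\]
is the null space of a bounded non-negative form on $\cH$. So it is a closed subspace of $\cH$, and hence of $\F$. Moreover, the two inner products agree as soon as one argument lies in $H$.

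\begin{lem}\label{lem:transfer}
If $f\in\cH$ and $f(a)=0$, then $f/(z-a)\in H$.
\end{lem}

\begin{proof}
Assume $f\neq0$ and take $p_n$ as in (b). By Hurwitz's theorem, $p_n$ has a zero $a_n\to a$. The polynomials $q_n=p_n/(z-a_n)$ belong to $\mathcal P_n$, and $G_nq_n\to g=f/(z-a)$ locally uniformly. For $r>|a|$, splitting the integral at $\partial D_r$ gives
\[\limsup_{n\to\infty}\|q_n\|_n^2\le\int_{D_r}|g|^2d\mu+\frac{\|f\|_K^2}{(r-|a|)^2}.\]
Let $r\to\infty$ and apply (a). We obtain $g\in\cH$ and $\|g\|_K\le\|g\|$.
\end{proof}

Suppose that $\dim\cH=\infty$. By the lemma, $H$ is an infinite-dimensional division space, so $H=H_S$ by Theorem \ref{thm:div}. Given $f\in\cH$, choose $h\in H$ with $h(0)=f(0)$. Then $(f-h)/z\in H$, and Proposition \ref{prop:models}$(ii)$ gives $f\in H$. Thus $\cH=H_S$ isometrically, and $K=K_S$.

Suppose now that $\dim\cH=m<\infty$. If $m=0$, the limit is empty. Otherwise $\cH$ is a division space, so $\cH=H_{m,G}$ as a set, and $H\supset H_{m-1,G}$ by the lemma. Let $e$ be a unit vector of $H_{m,G}\ominus H_{m-1,G}$ in $\F$. It is also orthogonal to $H_{m-1,G}$ in $\cH$, whence
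\[K(z,w)=K_{H_{m-1,G}}(z,w)+\theta\,e(z)\overline{e(w)},\qquad\theta=\|e\|_K^{-2}\in(0,1].\]
The determinants of this kernel are affine in $\theta$, so the limit is $(1-\theta)\P_{m-1,G}+\theta\P_{m,G}$. \qed

\subsection{The proof of Theorem \ref{thm:univ}}
Let $V_n$ be the function \eqref{eq:droplet} for $\Sigma_n$, and put $u_n=Q_n-V_n$. On any fixed disc, for large $n$, we have $u_n\ge0$, $u_n=0$ on $\Sigma_n$, and $\Delta u_n=(1-\chi_{\Sigma_n})\Delta Q_n$. The sets $\Sigma_n$ meet a fixed disc, so Proposition \ref{prop:compact} applies. Any limit $u$ satisfies $\Delta u=1-\chi_S$ and vanishes almost everywhere on $S$. Since $\Delta u=0$ almost everywhere on $\{u=0\}$, the sets $S$ and $\{u=0\}$ agree up to a null set. By Proposition \ref{prop:sakai}, we may take $S$ to be an unbounded conic region, and $u_n\to u_S$ locally uniformly.

Let $R_n=k_n(z,z)e^{-Q_n(z)}$ be the intensity of $\P_n$. We claim that, for large $n$ and with $c>0$ independent of $n$,
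\begin{equation}\label{eq:twosided}
c(1+|z|^2)^{-5}e^{-u_n}\le R_n\le e^{M}e^{-u_n}.
\end{equation}

The upper bound is the usual weighted maximum principle. Let $p\in\mathcal P_n$ have norm $1$, and let $w\in\Sigma_n$. The function $|p|^2\exp(-Q_n+M|z-w|^2)$ is subharmonic in $\{|z-w|<1\}$, so $|p(w)|^2\le e^{M+V_n(w)}$. The function $\log|p|^2-V_n$ is subharmonic outside $\Sigma_n$ and tends to $-\infty$ at infinity. It is therefore at most $M$ everywhere.

For the lower bound, fix a disc whose intersection with $S$ has $A$-measure greater than $3$. For large $n$, Lemma \ref{lem:peak} applies to $V_n$ with this disc. Since $V_n=N_n\log|z|^2+O(1)$ at infinity, the resulting function $f$ is a polynomial of degree less than $N_n$. Since $V_n\le Q_n$, we get
\[k_n(w,w)^{-1}\le\|f\|_n^2\le C(1+|w|^2)^5e^{-V_n(w)},\]
which proves \eqref{eq:twosided}.

By Theorem \ref{thm:limits}, every subsequence of $\P_n$ has a convergent subsequence. By \eqref{eq:twosided}, the intensity $R$ of its limit satisfies $R\approx e^{-u_S}$. The finite processes in Theorem \ref{thm:limits} are excluded, because their intensities have Gaussian decay while $S$ is unbounded. So the limit is $\P_H$ for a division space $H$, and $H=H_S$ by Lemma \ref{lem:compare}$(ii)$. \qed

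\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Put $p_N=0$ in case $(i)$, and let $Q_N(z)=NQ(p_N+z/\ell_N)$. Then $\Delta Q_N(z)=\Delta Q(p_N+z/\ell_N)/\Delta Q(0)$. This function tends to $1$ locally uniformly, and is uniformly bounded within distance $1$ of the droplet $\Sigma_N=\ell_N(\Sigma-p_N)$. The slopes of the boundary arcs tend to $0$ at the origin, and in case $(ii)$ this also forces $\ell_Ny_N\to\infty$. Hence $\Sigma_N$ converges to the stated half-plane or strip, and Theorem \ref{thm:univ} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:gibbs}}\label{sec:gibbs}
\subsection{From conditional measures to the whole process}\label{sec:forward}
Let $\P$ be a Gibbs state. Fix a countable convergence determining family of functionals $F(X)=\exp(-\sum_{z\in X}\phi(z))$, with $\phi\ge0$ continuous and compactly supported. As in \cite{BL}, each sequence $\E[F|\G_r]$, $r\in\N$, is a reverse martingale, and it converges almost surely to $\E[F|\G_\infty]$. So, almost surely, the conditional law of $X\cap D_r$ given $\G_r$ converges weakly to $\P(\,\cdot\,|\G_\infty)$.

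These conditional laws are orthogonal polynomial ensembles whose potentials $|z|^2-h$ have Laplacian $1$ on $D_r$. Their weights are thus asymptotically flat, and $\P(\,\cdot\,|\G_\infty)$ is one of the processes of Theorem \ref{thm:limits}. The total number of particles is $\G_\infty$-measurable, which rules out the mixtures with $0<\theta<1$. This proves the first assertion.

\subsection{Conditional measures of conic processes}
For $\P_{m,G}$, Definition \ref{def:gibbs} holds with
\[h(z)=\log|G(z)|^2+\sum_{w\in X\setminus D_r}\log|z-w|^2 .\]
For the infinite processes we compare subspaces of functions with prescribed zeros, following an idea of \cite{Bu}, \cite{BQ}.

\begin{prop}\label{prop:converse}
For every unbounded conic region $S$, the process $\P_S$ is a Gibbs state.
\end{prop}

\begin{proof}
Write $H=H_S$ and $D=D_r$, and let $\rho>2r$. Expansion in monomials shows that $\|f\|_\rho^2=\int_{|z|\ge\rho}|f|^2d\mu$ defines an equivalent norm on $\F$. Let $L$ be the reproducing kernel of $H$ for this norm. Its restriction to $W=D_\rho$ is $K_W(1-K_W)^{-1}$, where $K=K_S$. So the Janossy densities of $\P_S$ in $D_\rho$ are a constant multiple of $L[Z]=\det(L(z,w))_{z,w\in Z}$.

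For a finite multiset $Z$, let $q_Z$ be the monic polynomial with zeros $Z$, and put
\[\gamma_Z(w)=\sup\{|f(w)|^2:\ f\text{ entire},\ q_Zf\in H,\ \|q_Zf\|_\rho\le1\}.\]
By the division property, the non-zero space $\{f:q_Zf\in H\}$ depends only on $\#Z$, decreases with $\#Z$, and has no common zero. In particular $\gamma_Z>0$. The formula for a ratio of Gram determinants reads
\[L[Z\cup\{w\}]=L[Z]\,|q_Z(w)|^2\gamma_Z(w).\]

Condition on $X\cap(D_\rho\setminus D)=Y$ and $\#(X\cap D)=m\ge1$, and let $\nu_\rho$ be the resulting symmetric law on $D^m$. Its density with respect to $\mu^{\otimes m}$ is proportional to
\begin{equation}\label{eq:cond}
\prod_{i<j}|z_i-z_j|^2\prod_{i=1}^m|q_Y(z_i)|^2\,\gamma_{Y\cup\{z_1,\dots,z_{i-1}\}}(z_i).
\end{equation}
In what follows, the constants depend only on $m$ and $r$. For $|z|\ge\rho$ and $w\in D$ we have $|z-w|=(1+O(1/\rho))|z|$. So the last factor in \eqref{eq:cond} equals $(1+O(1/\rho))\gamma_{i-1}(z_i)$, where $\gamma_j$ corresponds to $Y$ together with $j$ copies of $0$. As \eqref{eq:cond} is symmetric in $z_1$ and $z_i$, the ratio $\gamma_{i-1}/\gamma_Y$ is constant on $D$ up to a factor $1+O(1/\rho)$.

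Next, $\gamma_Y$ is the diagonal of a reproducing kernel. Bergman's extremal formula for its curvature gives, for $w\in D$,
\[0\le\Delta\log\gamma_Y(w)=\frac{\gamma_{Y\cup\{w\}}(w)}{\gamma_Y(w)}\le\frac1{(\rho-r)^2},\]
where we used $\|(z-w)q_Yf\|_\rho\ge(\rho-r)\|q_Yf\|_\rho$. Hence $\log\gamma_Y$ is within $O(\rho^{-2})$ of a harmonic function on $D$. Altogether, $\nu_\rho$ is within $O(1/\rho)$, in total variation, of an $m$-point orthogonal polynomial ensemble on $D$ with weight $\omega_\rho=e^{h_\rho}\mu$, where $h_\rho$ is harmonic. We normalize $\omega_\rho(D)=1$.

Let $\rho\to\infty$ along the integers. By martingale convergence, $\nu_\rho$ almost surely converges weakly on $D^m$ to the conditional law given $\G_r$. In particular the sequence is tight. The intensity measure of an orthogonal polynomial ensemble dominates its normalized weight, so the measures $\omega_\rho$ are tight in $D$.

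The functions $e^{h_\rho}$ are subharmonic with bounded integrals, so the $h_\rho$ are locally bounded above. By Harnack's principle, a subsequence converges locally uniformly, either to $-\infty$ or to a harmonic function $h$. Tightness excludes the first case, and in the second it gives $\omega_\rho\to e^h\mu$ in total variation. The Vandermonde factor is bounded on $D^m$, so the limit of $\nu_\rho$ is the orthogonal polynomial ensemble with weight $e^h\mu$.
\end{proof}

\subsection{End of the proof}
It remains to check purity. An event of $\G_\infty$ does not distinguish between finite configurations of the same cardinality, so $\P_{m,G}$ is pure.

For $\P_S$, Proposition \ref{prop:converse} and Section \ref{sec:forward} give $\P_S(\,\cdot\,|\G_\infty)=\P_{H(X)}$ for a random closed subspace $H(X)\subset\F$. We have $\E R_{H(X)}=R_S$ almost everywhere, and so
\[\E\int\frac{R_{H(X)}(z)}{R_S(z)}\,\frac{dA(z)}{(1+|z|^2)^2}<\infty .\]
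By Lemma \ref{lem:compare}$(i)$, we get $H(X)\subset H_S$ almost surely. Then $R_{H(X)}\le R_S$, and equality of the means forces $H(X)=H_S$ almost surely. So $\G_\infty$ is trivial, and Theorem \ref{thm:gibbs} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:stat}]
The sigma-algebra $\G_\infty$ is invariant under translations. If $\P$ is translation invariant, the intensity $R$ of $\P(\,\cdot\,|\G_\infty)$ is therefore a stationary random function. For a conic process other than the Ginibre process and the empty one, we have $R(0)>0$ and $R(kv)\to0$ as $k\to+\infty$, for at least one $v\in\{\pm1,\pm i\}$. By the Poincar\'e recurrence theorem, this event has probability zero.
\end{proof}

\end{document}
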